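\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\S{\mathbb{S}}
\title[Nonpositively curved link complements]{Nonpositively curved link complements in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sphere of dimension at least two contains a link whose complement has a complete, finite volume metric of bounded nonpositive curvature, and that every closed PL manifold of such a dimension contains a link with locally CAT(0) exterior. It follows that each of these manifolds is the quotient of a closed, locally CAT(0) manifold by an isometric involution.
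\end{abstract}
\maketitle

\section{Introduction}
This paper is about making an arbitrary manifold nonpositively curved by drilling out a link.\footnote{A \emph{link} in a closed $n$-manifold is a nonempty, closed, possibly disconnected $(n-2)$-submanifold $Z$ with a neighborhood $Z\times\D^2$. Its \emph{exterior} is what is left after removing the interior of this neighborhood.} In dimension three this is well understood: Myers \cite{myers82} showed that every closed orientable $3$-manifold contains a hyperbolic knot. In higher dimensions knotted spheres are of no use, since their complements are not aspherical unless the knot group is $\Z$ \cite{dyervasquez}. Other links do better. Ivan\v{s}i\'c \cite{ivansic} found five tori in $S^4$ with finite volume hyperbolic complement, and further examples are studied in \cite{irt,martelli}. This raises the question of what can be done in $S^n$ for $n\geq5$, and in other manifolds. For $n\geq 5$ we are not aware of an earlier link in $S^n$ with a finite volume, nonpositively curved complement.

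A closely related question is due to Gromov (\cite{gromovmanifolds}, see also \cite{panovpetrunin}). He asked whether every closed smooth $n$-manifold is PL homeomorphic to the quotient of $\mathbb H^n$ by a discrete, cocompact group of isometries. Hyperbolization \cite{gromovhyperbolic,dj,charneydavis,ontaneda} does not answer this, even if variable curvature is allowed. It gives a nonpositively or negatively curved manifold that maps onto the given one, but the map is not a quotient by a group of isometries.

We answer both questions, in all dimensions, with ``hyperbolic'' replaced by ``nonpositively curved''. We do not obtain constant or strictly negative curvature.

\begin{theorem}\label{maintheorem}
Let $M$ be a closed, connected PL manifold of dimension $n\geq2$. Then $M$ contains a link $Z$ whose exterior has a locally CAT(0) metric that is a product $Z\times\S^1\times[0,\varepsilon)$ near the boundary. If $M=S^n$, the metric can be taken to be a smooth Riemannian metric of nonpositive sectional curvature.
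\end{theorem}

In particular, $Z$ and its exterior are aspherical and the boundary of the exterior is $\pi_1$-injective. The two corollaries below address the two questions.

\begin{corollary}\label{finitevolume}
For every $n\geq2$ there is a link in $S^n$ whose complement is homeomorphic to a complete, finite volume Riemannian manifold with sectional curvature $-1\leq K\leq0$.
\end{corollary}

\begin{corollary}\label{involution}
Every closed, connected PL manifold $M$ of dimension $n\geq2$ has a double cover $N$, branched along a link, with a locally CAT(0) metric for which the covering involution is an isometry. Thus $M$ is the quotient of the CAT(0) manifold $\widetilde N$ by a discrete, cocompact group of isometries. If $M=S^n$, then $N$ can be taken Riemannian.
\end{corollary}

\begin{remark}
If $M$ is smooth, then these links can be isotoped to be smooth, by the product structure theorem \cite{hirschmazur} applied to the open set $Z\times\R^2\subset M$.
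\end{remark}
\bigskip

\noindent
\textbf{The construction} starts from an idea of Avramidi and Nguy\~{\^e}n-Phan \cite{an}. If a codimension two submanifold has a neighborhood that is a metric product, then one can drill it out or do surgery on it by changing only the two dimensional normal factor, and submanifolds that cross orthogonally can be treated at the same time. They apply this to manifolds that are nonpositively curved to begin with, and so do \cite{clmm}. We use surgery in the normal factor to build a link in a \emph{simplex}, whose exterior is nonpositively curved and has totally geodesic faces meeting at right angles. Substituting this simplex into a triangulation, as is done in hyperbolization, gives the theorem. The manifold does not change, because filling the link back in returns an ordinary simplex.

The link is built by induction on dimension. A prism $\Delta^{n-1}\times[0,1]$ becomes a simplex if we merge two adjacent faces.\footnote{Merging faces of a polytope to produce branched covers of spheres also appears in work on hyperelliptic manifolds, see \cite{erokhovets} and the references there.} Straightening the corner between them costs positive curvature, and we pay for it by drilling a new component parallel to the corner. The new component crosses the old link. We get rid of the crossing by a second surgery, which takes place in the four dimensional normal factor and uses one fixed block in all dimensions. This block is assembled from hyperbolic tangles.
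\newline

\noindent
\textbf{An example.} For $n=2$ the link is a point, and its exterior is a right-angled triangle with a hole. Eight copies form a sphere with eight holes. For $n=3$, multiply by an interval and merge a side of the prism with its bottom. The link in the resulting tetrahedron consists of two arcs, the old point times the interval and an arc parallel to the merged edge. The first crossing appears for $n=4$, where the new component is a disk and meets the old link in a point.

\section{Preliminaries}
\subsection{Right-angled manifolds}
A \emph{manifold with faces} is a compact manifold with corners $X$, whose boundary is a union of faces $\partial_iX$ indexed by a finite set of \emph{colors}. A face may be empty or disconnected, and a point on a corner of codimension $k$ lies in exactly $k$ faces. Smooth manifolds are given their Whitehead PL structures, and $\cong$ denotes a PL homeomorphism preserving colors.

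\begin{definition}
A smooth manifold with faces is \emph{right-angled} if it has a nonpositively curved Riemannian metric which, near a point lying in exactly $k$ faces, is the product of the intersection of those faces with $[0,\varepsilon)^k$.
\end{definition}

Faces and products of right-angled manifolds are right-angled. So is the result of gluing two disjoint components of faces by an isometry that respects the remaining colors. No smoothing is needed, since the metric is a product on both sides.

Let $\S^1=\partial\D^2$ be a circle of length $\delta$, where $\delta$ is a constant fixed in Subsection \ref{pants}. A face $\partial_aX$ is \emph{round} if it comes with an isometry to $A\times\S^1$, respecting the other colors, for some right-angled manifold $A$. We call $A$ the \emph{base} and the projection to $\S^1$ the \emph{circle coordinate}. We allow at most two colors of round faces. If $\partial_aX=A\times\S^1$ and $\partial_bX=B\times\S^1$, we require their intersection to be $C\times\S^1\times\S^1$, where the two circles are the two circle coordinates and $\partial_bA=C\times\S^1=\partial_aB$. The \emph{filling} of $X$ is
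$$
\widehat X=X\cup(A\times\D^2)\cup(B\times\D^2)\cup(C\times\D^2\times\D^2).
$$
It is a manifold with faces, with the remaining colors. So $X$ is the exterior in $\widehat X$ of two codimension two submanifolds that cross along $C$.

\subsection{The building blocks (holed polygons and knotted solid tori)}

\begin{lemma}\label{polygon}
For $k\geq2$, a $k$-gon with an open disk removed from its interior has a right-angled metric in which the $k$ sides have any prescribed positive lengths.
\end{lemma}

\begin{proof}
Arrange five flat rectangles of sizes $e_i\times e_{i+1}$, $i\in\Z/5$, around a common vertex. This gives a pentagon with right angles, sides $s_i=e_{i-1}+e_{i+1}$, and one cone point of angle $5\pi/2$. Smooth the cone point by a rotationally symmetric metric with a convex warping function. Taking $e_1=e_2=\eta$ small and $e_4=1-\eta$, we get $s_3=s_5=1$, while the adjacent sides $s_1,s_2>\eta$ are arbitrary. Glue $k$ such pentagons cyclically along their sides of length one. The sides $s_4$ form the hole, and each side of the $k$-gon is made of an $s_2$ and an $s_1$.
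\end{proof}

Call a compact, orientable $3$-manifold with nonempty boundary \emph{excellent} if it is irreducible, is not a ball, has incompressible boundary, and contains no essential torus or annulus. We will use the following two theorems.

\begin{theorem}[Myers, {\cite[Theorem 1.1]{myers93}}]\label{myers}
Let $Y$ be a compact, connected, orientable $3$-manifold and $J\subset Y$ a nonempty, compact, proper $1$-manifold meeting every sphere in $\partial Y$ in at least two points. Then $J$ is homotopic, relative to its boundary, to a $1$-manifold with excellent exterior.
\end{theorem}

\begin{theorem}[Thurston, see \cite{kapovich}]\label{thurston}
Let $Y$ be excellent and let $\mathcal A\subset\partial Y$ be a disjoint union of annuli and tori whose complement in $\partial Y$ consists of pairs of pants. Then $Y-\mathcal A$ has a complete, finite volume hyperbolic metric with totally geodesic boundary.
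\end{theorem}

\begin{lemma}\label{solidtorus}
The solid torus contains a knot with exterior $H$ such that every flat metric on $\partial H$ extends to a right-angled metric on $H$.
\end{lemma}

\begin{proof}
By the two theorems, there is a knot with hyperbolic exterior. In a torus cusp one can keep the curvature nonpositive while passing to a product end, whose cross section is any sufficiently small multiple of a given flat metric (\cite{leeb}, or \cite[Section 2.1]{an}). Do this in both cusps with the same multiple, truncate, and rescale.
\end{proof}

\subsection{A special case}
Most of the work goes into the version of Theorem \ref{maintheorem} for a simplex. Give the facet of $\Delta^n$ opposite to the vertex $i$ the color $i$.

\begin{proposition}\label{simplex}
For every $n\geq1$ there is a right-angled $n$-manifold $X^n$ with colors $0,\dots,n,*$ such that
\begin{enumerate}
\item the face $\partial_*X^n$ is round, and is nonempty if $n\geq2$, and
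\item $\widehat{X^n}\cong\Delta^n$.
\end{enumerate}
\end{proposition}

\subsection{The general case}
We now deduce the results in the introduction from Proposition \ref{simplex}. Write $X=X^n$.

\subsubsection{\textbf{Spheres}}\label{spheres}
Take $2^{n+1}$ copies of $X$, indexed by $(\Z/2)^{n+1}$, and glue two of them along $\partial_iX$ when their indices differ only in the $i$-th place. The result is a right-angled manifold with a single face, which is round. Its filling consists of $2^{n+1}$ simplices forming the boundary of a cross-polytope, so it is $S^n$. This proves the last sentence of Theorem \ref{maintheorem}.

\subsubsection{\textbf{Proof of Theorem \ref{maintheorem} given Proposition \ref{simplex}}}
Let $K$ be the barycentric subdivision of a PL triangulation of $M$. It is a flag complex, and its vertices are colored $0,\dots,n$ by dimension. For a nonempty simplex $\sigma$ of $K$, let $X_\sigma$ be the intersection of the faces $\partial_iX$ over those $i\in\{0,\dots,n\}$ that are not colors of vertices of $\sigma$. The colors give identifications $\widehat{X_\sigma}\cong\sigma$, compatible with passing to faces. Let
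$$
H_\sigma=\{y\in[0,1]^{K^{(0)}}: y_v=1\text{ for }v\in\sigma,\text{ and the support of $y$ spans a simplex}\}.
$$
This is the dual cell of $\sigma$, cubulated as the cone on the link of $\sigma$. That link is flag, so $H_\sigma$ is CAT(0) by Gromov's link condition \cite[II.5.20]{bh}. Give
$$
E=\bigcup_{\sigma}X_\sigma\times H_\sigma\ \subset\ X\times[0,1]^{K^{(0)}}
$$
the path metric coming from the product metrics on the pieces.

Take $(x,y)\in E$. Let $\tau$ be spanned by the vertices $v$ with $y_v=1$, and let $\rho$ be the smallest face of $\tau$ with $x\in X_\rho$. The pieces containing $(x,y)$ are those with $\rho\subset\sigma\subset\tau$, and near this point we have isometries
$$
X_\sigma=X_\rho\times[0,\varepsilon)^{\sigma-\rho},\qquad H_\sigma=H_\tau\times[0,\varepsilon)^{\tau-\sigma},
$$
where the exponents are sets of vertices. The pieces therefore fit together like orthants, and $E$ is locally isometric to $X_\rho\times H_\tau\times\R^{\tau-\rho}$. So it is locally CAT(0). The faces $\partial_*X_\sigma\times H_\sigma$ fit together to form its boundary $Z\times\S^1$, which has a product neighborhood.

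It remains to see that the filling $E\cup(Z\times\D^2)=\bigcup\sigma\times H_\sigma$ is $M$. Realize $H_\sigma$ as the set of points of $|K|$ whose barycentric coordinates attain their maximum at every vertex of $\sigma$. The map $(x,y)\mapsto(x+y)/2$ from $\bigcup\sigma\times H_\sigma$ to $|K|$ is then PL. It is a bijection: given $z\in|K|$, there is a unique $t>0$ with $\sum_v\max(2z_v-t,0)=1$, and the only preimage of $z$ is given by $x_v=\max(2z_v-t,0)$ and $y_v=\min(2z_v,t)$. \qed

\subsubsection{\textbf{Proof of the corollaries}}
Let $E$ be the exterior in Theorem \ref{maintheorem} and let $Z'=Z\times\{p,q\}\subset Z\times\D^2$ consist of two parallel copies of the link.

Flatten one cusp of a hyperbolic thrice-punctured sphere to a cylinder, truncate it and rescale. This gives $\D^2-\{p,q\}$ a complete, finite area metric of bounded nonpositive curvature that is a product near the boundary $\S^1$. For $M=S^n$, attaching $Z\times(\D^2-\{p,q\})$ to $E$ and rescaling gives the metric on $S^n-Z'$ required by Corollary \ref{finitevolume}.

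The involution $(\theta,t)\mapsto(-\theta,-t)$ of the flat annulus $\S^1\times[-1,1]$ exchanges the boundary circles, and its quotient is a disk with two branch points. Attach one copy of $E$ to each end of $Z\times\S^1\times[-1,1]$, so that the involution extends by exchanging the two copies. The result $N$ is locally CAT(0), is Riemannian if $E$ is, and is a double cover of $M$ branched along $Z'$. This proves Corollary \ref{involution}. \qed

\section{Proof of Proposition \ref{simplex}}
\subsection{Base case}
We take $X^1$ to be an interval, with ends colored $0$ and $1$ and with $\partial_*X^1$ empty.

\subsection{Inductive step}
Let $W=X^{n-1}\times[0,1]$. Its faces coming from the colors $0,\dots,n-2$ keep their colors, and we name the others
\begin{align*}
\partial_pW&=\partial_{n-1}X^{n-1}\times[0,1],&\partial_qW&=X^{n-1}\times\{0\},\\
\partial_aW&=\partial_*X^{n-1}\times[0,1],&\partial_nW&=X^{n-1}\times\{1\}.
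\end{align*}
We want to replace $p$ and $q$ by a single face of color $n-1$. Let $R=\partial_pW\cap\partial_qW$. By Lemma \ref{polygon} and rescaling, there is a right-angled holed triangle $Y$ whose hole has length $\delta$ and whose sides have a common length $\ell$. Color its sides $p,q,n-1$ and its hole $b$. Put
\begin{equation}\label{merge}
W'=W\cup(\partial_pW\times[0,\ell])\cup(\partial_qW\times[0,\ell])\cup(R\times Y).
\end{equation}
Here the two collars are attached to $W$ along their ends $0$, and their other ends get the color $n-1$. Each collar has a face $R\times[0,\ell]$, and these are glued to the faces of $R\times Y$ colored $p$ and $q$. Four right angles meet along $R$. So $W'$ is right-angled, and it has colors $0,\dots,n$ and two round faces $a$ and $b$. The face $b$ is nonempty.

We claim that $\widehat{W'}\cong\Delta^n$. This filling is obtained by applying \eqref{merge} to the prism $\Delta^{n-1}\times[0,1]$, with a solid triangle in place of $Y$. In the prism, an intersection of faces with colors in $\{0,\dots,n-2,n\}$ is $\tau\times[0,1]$ or $\tau\times\{1\}$, where $\tau$ is a face of $\Delta^{n-1}$ containing the vertex $n-1$. The corresponding intersection in $\widehat{W'}$ is obtained from this by attaching balls along boundary balls, so it is a ball. Let $\tau'$ be the facet of $\tau$ opposite to the vertex $n-1$, which is empty if $\tau$ is that vertex. Intersecting further with the face $n-1$ gives, in the two cases,
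$$
\tau\cup(\tau'\times[0,\ell])\cup(\tau'\times[0,1])\qquad\text{and}\qquad\tau'.
$$
So any $k\leq n$ of the faces of $\widehat{W'}$ meet in a ball of dimension $n-k$, and all $n+1$ have empty intersection. Coning, starting from the vertices, gives $\widehat{W'}\cong\Delta^n$.

The only thing wrong with $W'$ is that its two round faces may meet. The next subsection repairs this, and so finishes the induction.

\subsection{Removing a crossing by surgery in the normal factor}
The repair uses the following block, which is built in Section \ref{blocksection}.

\begin{lemma}\label{block}
There are right-angled disks with holes $P_a,P_b$, with outer boundary $\S^1$ and with each hole isometrically parametrized by $\S^1$, and a right-angled $4$-manifold $G$ with colors $a,b,*$, such that
\begin{enumerate}
\item $\partial_aG=\S^1\times P_b$ and $\partial_bG=P_a\times\S^1$, and these meet in $\S^1\times\S^1$,
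\item $\partial_*G$ is round, and on $\partial_aG$ and $\partial_bG$ its circle coordinate is given by the parametrizations of the holes, and
\item the filling $\widehat G$ of the face $*$ is a PL $4$-ball.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{crossing}
Let $X$ be right-angled, with round faces $a$ and $b$. Then there is a right-angled $X'$ with just one round face $*$ such that $\widehat{X'}\cong\widehat X$. The face $*$ is nonempty if $a$ or $b$ is.
\end{proposition}

\begin{proof}
With $A,B,C$ as in the definition of the filling, set
$$
X'=X\cup(A\times P_a)\cup(B\times P_b)\cup(C\times G).
$$
The second and third pieces are glued to $X$ along the outer boundaries of $P_a$ and $P_b$. They have faces $C\times P_a\times\S^1$ and $C\times\S^1\times P_b$, which we glue to $C\times\partial_bG$ and $C\times\partial_aG$. Again four right angles meet along the corner, so $X'$ is right-angled. By (2), the holes of $P_a$ and $P_b$ (times $A$ and $B$) and $C\times\partial_*G$ form one round face. Filling it turns $P_a$ and $P_b$ into disks, and turns $G$ into a ball whose boundary is identified with $\partial(\D^2\times\D^2)$. This identification extends over the ball by coning, so $\widehat{X'}\cong\widehat X$.
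\end{proof}

\section{The block $G$}\label{blocksection}
We will start with a product of two disks with holes, and remove its crossings by tubing along tangles. For the tangle exteriors to fit, we must be able to prescribe the metrics on their faces. This is possible because thrice-punctured spheres are rigid.

\subsection{Standard pants}\label{pants}
Fix smooth, positive, convex, nonincreasing functions $f,h$ on $\R$ such that
\begin{itemize}
\item $h(t)=e^{-t}/2$ for $t\leq0$, and $h$ is constant for $t\geq1$,
\item $f(t)=e^{-t}/2$ for $t\leq2$, and $f$ is constant for $t\geq3$.
\end{itemize}
Set $\delta=f(3)$. In each cusp of the hyperbolic thrice-punctured sphere, replace $dt^2+(e^{-t}/2)^2dx^2$, $x\in\R/\Z$, by $dt^2+f(t)^2dx^2$ and truncate at $t=4$. The result is a right-angled surface $\Pi$, the \emph{standard pants}. Each of its diffeomorphisms is isotopic to an isometry.

A right-angled surface is \emph{admissible} if it is built from copies of $\Pi$ and flat cylinders of circumference $\delta$, with one cylinder between any two adjacent pants and one along each boundary circle. The positive lengths of the cylinders and the twists in the gluings are arbitrary.

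\begin{lemma}\label{core}
Let $Y$ be excellent and let $\mathcal A\subset\partial Y$ be a disjoint union of annuli whose complement consists of pants. Then $Y$ has a right-angled metric whose faces are these pants, each isometric to $\Pi$, and the annuli, each a flat cylinder.
\end{lemma}

\begin{proof}
Give $Y-\mathcal A$ the metric of Theorem \ref{thurston}. Each annulus becomes a cusp $[0,\infty)\times\R/\Z\times[0,w]$ with metric $dt^2+(e^{-t}/2)^2(dx^2+dy^2)$. These cusp neighborhoods are embedded and disjoint, by Shimizu's lemma \cite{shimizu} applied to the double. Change the metric in them to
$$
dt^2+f(t)^2dx^2+h(t)^2dy^2
$$
and truncate at $t=4$. In the orthonormal coordinate frame the curvature operator is diagonal, with sectional curvatures $-f''/f$, $-h''/h$ and $-f'h'/(fh)$, so the curvature is nonpositive. The pants are totally geodesic copies of $\Pi$. The metric is a product near the annuli, and also near the pants where $t>1$. We must make it a product near the rest of the pants.

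In a collar $0\leq s\leq\eta$ of the pants, the metric is $ds^2+g_s$. Let $\nu=\partial_s$, and let $\mathrm{II}=\frac12\partial_sg_s$ be the second fundamental form of the level sets. It vanishes at $s=0$, and it is positive semidefinite because the curvature is nonpositive. Take $\eta<1/2$ so small that $\det \mathrm{II}\leq1/2$. Choose a smooth convex function $\phi\colon[-\eta,\eta]\to[0,\eta]$ that vanishes near $-\eta$ and is the identity near $\eta$, and replace the collar by the metric $ds^2+g_{\phi(s)}$, $-\eta\leq s\leq\eta$. This is a product near the pants. It is still a product over the part of the pants where $t\geq3/2$, so we only need to check the curvature over the remaining part. There $t\leq2$ throughout the collar.

Write $\mathcal R(U,V)=\langle R(U,V)V,U\rangle$ for the old metric at height $\phi(s)$, and $\mathcal R'$ for the new one at height $s$. For orthonormal $U,V$ tangent to a level set and $c\in\R$, the Gauss, Codazzi and Riccati equations give
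\begin{align*}
\mathcal R'(\nu,V)&=(\phi')^2\mathcal R(\nu,V)-\phi''\,\mathrm{II}(V,V),\\
\mathcal R'(U+c\nu,V)&=\mathcal R(U+c\phi'\nu,V)+(1-(\phi')^2)\det \mathrm{II}-c^2\phi''\,\mathrm{II}(V,V).
\end{align*}
Every $2$-plane has a basis of one of these two kinds. So it is enough to show that, for all $c$,
\begin{equation}\label{margin}
\mathcal R(U+c\nu,V)\leq-1/2.
\end{equation}
This is clear where the metric is hyperbolic. In a cusp, put $\mu=-h'/h\geq0$. The vector $\nu$ lies in the $(t,y)$-plane, and the level set is spanned by the unit vector $e_x$ and a unit vector $u\perp\nu$ in that plane. If the normal geodesic started at depth $t_0$, then Clairaut's relation and the convexity of $h$ give
$$
u_y^2=\nu_t^2=1-\frac{h(t_0)^2}{h(t)^2}\leq\frac{2(h(t)-h(t_0))}{h(t)}\leq2\mu\eta\leq\mu .
$$
Contracting $(U+c\nu)\wedge V$ with $e_x$ gives a vector $v$ in the $(t,y)$-plane with $\langle v,u\rangle=\pm1$. Since $-f''/f=-1$ and $-f'h'/(fh)=-\mu$ for $t\leq2$, we have $\mathcal R(U+c\nu,V)\leq-(v_t^2+\mu v_y^2)$. On the other hand,
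$$
1=(v_tu_t+v_yu_y)^2\leq2(v_t^2u_t^2+v_y^2u_y^2)\leq2(v_t^2+\mu v_y^2).
$$
This proves \eqref{margin}.
\end{proof}

\subsection{Tangles with a prescribed top}
Let $S$ be a compact, connected, oriented surface with nonempty boundary, and let $S^\circ$ be $S$ with finitely many holes cut out of its interior. Suppose that $S^\circ$ has an admissible metric and that each hole is isometrically parametrized by $\S^1$. Choose one or more disjoint pairs of holes, so that the two holes in each pair are parametrized with opposite orientations. Let $S'$ be $S$ with only the unpaired holes cut out, and assume that $\chi(S')<0$.

\begin{lemma}\label{tangle}
There is a right-angled $3$-manifold $T$ with four faces, called top, bottom, side and $*$, with the following properties.
\begin{enumerate}
\item The top is isometric to $S^\circ$. The bottom is admissible and diffeomorphic to $S'$. The side consists of flat cylinders, one for each circle of $\partial S$.
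\item The face $*$ is round, and its circle coordinate extends the parametrizations of the holes of the top. It consists of a cylinder joining each pair of holes, a cylinder joining each unpaired hole to the bottom, and some tori.
\item $\widehat T\cong S\times[0,1]$, extending the identification of the top with $S^\circ\times\{1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $S\times[0,1]$ take an arc joining the centers of each pair of holes in $S\times\{1\}$, and an arc from the center of each unpaired hole down to $S\times\{0\}$. By Theorem \ref{myers} we can choose them to have excellent exterior $Y$. Let $\mathcal A\subset\partial Y$ consist of
\begin{itemize}
\item \emph{vertical} annuli: $\partial S\times[0,1]$ and the tubes around the arcs, and
\item \emph{horizontal} annuli: the cylinders between the pants of $S^\circ$, and neighborhoods of the curves of some pants decomposition of $S'$.
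\end{itemize}
Give $Y$ the metric of Lemma \ref{core}. The pants in the top are now the right ones, and it remains to correct the lengths and twists of the cylinders.

Let $Q$ be a holed polygon as in Lemma \ref{polygon}, and let $Q_\theta$ be the flat $\S^1$-bundle over $Q$ whose holonomy around the hole is rotation by $\theta$. It is right-angled, and is a product over each side of $Q$.

To each horizontal annulus attach a $Q_\theta$, where $Q$ is a holed bigon, along one of its two sides. The other side becomes a cylinder joining the adjacent pants into one smooth face. Its length is arbitrary by Lemma \ref{polygon}, and we can make its twist arbitrary by choosing $\theta$.

To each vertical annulus attach a $Q_\theta$, where $Q$ is a holed quadrilateral, along one of its sides. The two neighboring sides add cylinders of any desired lengths to the top or bottom, and the opposite side becomes the new vertical annulus. With these choices we make the top isometric to $S^\circ$ and the bottom admissible. A vertical annulus joining a pair of holes identifies them by an isometry that reverses the orientation induced from $S$. So it matches their parametrizations up to a rotation, and we choose $\theta$ to make this rotation trivial.

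The hole of each $Q_\theta$ is a flat torus. Glue to it the manifold $H$ of Lemma \ref{solidtorus}, so that the meridian of the solid torus is a section of the circle bundle. Choose the metric on $H$ to match this torus, and to make its other boundary torus a product of two circles, with the meridian of the knot as the factor $\S^1$. Call the result $T$. Its face $*$ is made of these tori and the annuli around the arcs, so (1) and (2) hold.

When the knots are filled in, each $Q_\theta\cup H$ becomes a disk times a circle, attached to $Y$ along an annulus running in the circle direction. This only adds a collar to $Y$. Filling in the arcs as well, we get $S\times[0,1]$. Our isometry of the top with $S^\circ$ may differ from the original identification by a diffeomorphism. That diffeomorphism preserves each hole, so it extends over $S$ and then over $S\times[0,1]$. This gives (3).
\end{proof}

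\subsection{Tubing}
Suppose that a right-angled $4$-manifold has round faces $\alpha$ and $\beta$, and that one component of $\alpha$ is $S^\circ\times\S^1$, where the holes of $S^\circ$ are the circles along which it meets $\beta$. These holes are parametrized by the circle coordinate of $\beta$. Given pairs of holes as in Lemma \ref{tangle}, glue $T\times\S^1$ to this component along its top. The bottom gets the color $\alpha$, the face $*$ gets the color $\beta$, and the side gets the color of the faces containing $\partial S\times\S^1$. We call this \emph{tubing along $S^\circ$}. It has the following effects.
\begin{itemize}
\item[(i)] The manifold is still right-angled, and $\alpha,\beta$ are still round.
\item[(ii)] The base $S^\circ$ is replaced by $S'$, so the crossings at the paired holes disappear. In the base of $\beta$, the two boundary circles belonging to each pair are joined by a flat cylinder, the circles belonging to unpaired holes receive flat collars, and some closed components are added.
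\item[(iii)] The filling does not change. Indeed, its piece $S\times\D^2$ is replaced by $(\widehat T\times\S^1)\cup(S\times\D^2)$, which is the same piece with a collar added along $S\times\S^1$.
\end{itemize}

\subsection{Proof of Lemma \ref{block}}
Let $P$ be an admissible disk with four holes $c_1,\dots,c_4$ and outer boundary $\S^1$. Parametrize $c_1,c_3$ counterclockwise and $c_2,c_4$ clockwise. Start with $P\times P$. It has outer faces $\S^1\times P$ and $P\times\S^1$, colored $a$ and $b$, and round faces
$$
\alpha_i=c_i\times P,\qquad\beta_j=P\times c_j\qquad(1\leq i,j\leq4).
$$
Its filling is $\D^2\times\D^2$. We cannot remove all the crossings on a face $\alpha_i$ at once, because a disk has positive Euler characteristic. So we first use some of the crossings to give the other faces genus.

Tube along the bases of $\alpha_1$ and $\alpha_2$ using the pair $\{c_1,c_2\}$, and along the bases of $\alpha_3$ and $\alpha_4$ using the pair $\{c_3,c_4\}$. In each case $S'$ is a disk with two holes, so Lemma \ref{tangle} applies.

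By (ii), $\beta_1$ and $\beta_2$ now form one face $\beta_{12}$. Its base consists of two copies of $P$, joined by one cylinder between the two copies of $c_1$ and another between the two copies of $c_2$, with collars added at $c_3$ and $c_4$. This is an admissible surface $S^\circ$, where $S$ is a torus with two boundary circles. It has four holes, two where $\beta_{12}$ meets $\alpha_3$ and two where it meets $\alpha_4$. An orientation of $S$ induces opposite orientations on the two copies of $P$. So the two copies of $c_3$ form an allowed pair, and so do the two copies of $c_4$. Since $\chi(S)=-2$, we can tube along $S^\circ$ using both pairs, with the roles of $\alpha$ and $\beta$ exchanged. Do the same for the face $\beta_{34}$, which meets only $\alpha_1$ and $\alpha_2$.

No crossings are left, so we may give all the round faces the color $*$. This is $G$. By (iii) its filling is a $4$-ball. The sides of the tangles have changed the faces $a$ and $b$ only by adding flat collars to the holes of their factors $P$. We call the resulting surfaces $P_b$ and $P_a$, respectively. This proves Lemma \ref{block}, and with it Proposition \ref{simplex} and Theorem \ref{maintheorem}. \qed

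\section{Miscellaneous}
\subsection{More Riemannian examples}
Say that a closed manifold is \emph{drillable} if it is the filling of a right-angled manifold whose whole boundary is one round face, possibly empty. The proofs of the corollaries show that, when this face is nonempty, such a manifold has a finite volume link complement of bounded nonpositive curvature and a nonpositively curved Riemannian double branched cover.

Real projective spaces are drillable, because the element $(1,\dots,1)$ of $(\Z/2)^{n+1}$ acts on the exterior in \ref{spheres} by an isometry that preserves the circle coordinate and extends to the antipodal map. Closed, nonpositively curved Riemannian manifolds are drillable with the empty link. Finally, a product of drillable manifolds is drillable: the product of the exteriors has two round faces, and Proposition \ref{crossing} applies. So the Riemannian conclusions hold, for instance, for all products of spheres and real projective spaces of dimensions at least two.

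\subsection{Can the metric always be Riemannian?}
For a general $M$ the metric on $E$ has singularities, which come from the dual cells $H_\sigma$. Our Riemannian metrics are locally products of factors of dimension at most three, and they extend over $Z\times\D^2$ as metrics of the same kind. Their Pontryagin forms therefore vanish, so this method cannot give a Riemannian exterior in $\mathbb{CP}^2$. We do not know whether every closed smooth manifold is drillable.

\begin{thebibliography}{99}
\bibitem{gromovmanifolds} M. Gromov, \emph{Manifolds: where do we come from? What are we? Where are we going?}, in The Poincar\'e conjecture, Clay Math. Proc. \textbf{19}, 2014.
\end{thebibliography}

\end{document}
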